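\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\def\dbar{\bar\partial}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\bbZ{\mathbb{Z}}
\def\bbR{\mathbb{R}}
\def\bbC{\mathbb{C}}

\title[]{Chern Classes of Stable Bundles on Calabi-Yau Threefolds and the Strominger System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a simply connected Calabi-Yau threefold the rank $r$ and the third Chern class of a stable bundle with $c_1=0$ are bounded by a constant times $|c_2|^2$. Conversely, all Chern classes with $r\geq 3$, $c_3$ even and $r+|c_3|\leq\epsilon|c_2|^2$ belong to stable bundles, when $c_2$ lies in a closed cone of products of K\"ahler classes. For given $c_1$ and $r\geq3$ we deduce the conjecture of Douglas, Reinbacher and Yau at large volume, and with finitely many exceptions if the Picard number is one. It also follows that the stable bundles which give solutions of the Strominger system in a given K\"ahler class form a bounded family, with no restriction on the rank.
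\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Strominger system \cite{Strom} couples a Hermitian metric on a complex threefold $X$ to a Hermitian-Yang-Mills connection on a bundle $E$. Extending work of Li and Yau \cite{LiYau}, Andreas and Garcia-Fernandez \cite{AG} showed that on a Calabi-Yau threefold every stable bundle with $c_1(E)=0$ and $c_2(E)=c_2(X)$ gives a solution; see \cite{CPY} for the Chern connection. This turns the existence problem into a question of algebraic geometry, on which they point out that general results are missing. Which ranks and Chern classes do stable bundles on a Calabi-Yau threefold have?

The expected answer is a conjecture of Douglas, Reinbacher and Yau \cite{DRY}, derived from the attractor mechanism. It predicts that stable sheaves exist in an explicit region of Chern classes, which in the heterotic case has the shape $r\lesssim|c_2|$, $|c_3|\lesssim r^{-1/2}|c_2|^{3/2}$. Andreas and Curio \cite{AC1,AC2} proved cases of the weaker statement in which only $c_2$ is prescribed, on elliptically fibered threefolds. On an arbitrary threefold, Maruyama \cite{Mar78} constructed stable bundles along special sequences of Chern classes, and B\u anic\u a and Putinar \cite{BP} realized prescribed Chern classes by bundles which need not be stable.

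In the opposite direction, the boundedness theorems of Maruyama and Langer \cite{Mar81,Lan} bound $c_3$ once the rank and $c_2$ are given, and inequalities for $\ch_3$ have recently been obtained in \cite{CF,LLPZ}. One difficulty which these results do not address is to bound the rank itself. Such a bound has to involve the fundamental group, since irreducible flat bundles can have any rank. A bound linear in $c_2$, with an explicit constant, was proposed in the first version of \cite{DRY} and withdrawn after a counterexample of Jardim.

In this paper we answer the question up to constant factors. The region occupied by stable bundles with $c_1=0$ turns out to be
$$
r+|c_3|\lesssim|c_2|^2,
$$
which is much larger than the conjectured one. We construct a stable bundle for each admissible choice of Chern classes in a region of this shape (Theorem~\ref{thm:existence}), and prove that all stable bundles lie in another such region (Theorem~\ref{thm:bound}). The first result gives the conjecture of \cite{DRY} at large volume, which is where its physical derivation applies, and up to finitely many exceptions for Picard number one. We do not prove the conjecture for the remaining small classes. The second result gives finiteness for the Strominger system in all ranks at once. Its proof also yields a strong Bogomolov inequality on every simply connected projective surface (Theorem~\ref{thm:surface}).

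\vskip .5cm
Section~\ref{sec:prelim} recalls the Strominger system and the conjecture. The results and the ideas behind them are described in Section~\ref{sec:method}. The existence theorem is proved in Section~\ref{sec:existence} and the bounds in Section~\ref{sec:bounds}. In Section~\ref{sec:examples} we obtain explicit solutions of the Strominger system on the quintic, among them solutions with three net generations. Section~\ref{sec:further} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

By a Calabi-Yau threefold we mean a \emph{simply connected} smooth projective threefold $X$ with trivial canonical bundle. Then $H^1(\cO_X)=H^2(\cO_X)=0$, so $\Pic X=H^2(X,\bbZ)$ and the K\"ahler classes are the real ample classes. We fix norms $|\cdot|$ on the real cohomology groups. Stability means slope stability for the degree $\deg S=c_1(S)\cdot\kappa^2$, where $\kappa$ is a K\"ahler class. By the Donaldson-Uhlenbeck-Yau Theorem \cite{UY}, a $\kappa$-polystable bundle with $c_1=0$ has a metric whose curvature $F$ satisfies $F\wedge\omega_0^2=0$, for a given K\"ahler form $\omega_0\in\kappa$. For this metric
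\begin{equation}\label{eq:energy}
\|F\|_{L^2}^2=\mathrm{const}\cdot c_2(E)\cdot\kappa .
\end{equation}
The same holds on a surface, with $c_2(E)$ on the right. Here and below, matrices are measured in the Hilbert-Schmidt norm unless stated otherwise.

Let $\Omega$ be a holomorphic volume form on $X$. The Strominger system for a Hermitian form $\omega$ and a Hermitian holomorphic bundle $E$ with $c_1(E)=0$ reads
\begin{equation}\label{eq:strominger}
F\wedge\omega^2=0,\qquad d(\|\Omega\|_\omega\,\omega^2)=0,\qquad i\partial\dbar\omega=\alpha'(\tr R\wedge R-\tr F\wedge F),
\end{equation}
where $R$ is the curvature of a unitary connection on $TX$. For any solution $c_2(E)=c_2(X)$, and $E$ is polystable with respect to the class $[\|\Omega\|_\omega\omega^2]$ (see \cite{LT}). Conversely, by \cite[Theorem~3.1]{AG}, a $\kappa$-stable bundle with $c_1(E)=0$ and $c_2(E)=c_2(X)$ gives a family of solutions of \eqref{eq:strominger} and of the heterotic equations of motion. If five-branes wrap an effective curve $W$, the topological condition becomes
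\begin{equation}\label{eq:fivebrane}
c_2(X)=c_2(E)+[W].
\end{equation}

The Riemann-Roch formula gives $\chi(E)-\chi(\det E)=\frac12(c_3-c_1c_2)$. Hence the Chern classes of a bundle on $X$ satisfy
\begin{equation}\label{eq:parity}
c_3\equiv c_1c_2 \pmod 2 .
\end{equation}
For $c_1=0$ the net number of generations is $|\chi(E)|=|c_3|/2$.

The conjecture of Douglas, Reinbacher and Yau \cite[Conjecture~1.1]{DRY} asserts that a stable reflexive sheaf of rank $r$ with Chern classes $c_1,c_2,c_3$ exists whenever there is a K\"ahler class $\tilde H$ with
\begin{equation}\label{eq:DRY}
\frac{2rc_2-(r-1)c_1^2}{2r^2}-\frac{c_2(X)}{24}=\tilde H^2,\qquad
\Big|\ch_3-\frac{c_1\ch_2}{r}+\frac{c_1^3}{3r^2}\Big|<C_0\,r\tilde H^3 .
\end{equation}
The numerical constant $C_0$ is normalized in different ways in \cite{DRY,AC1}, and our results hold for any value of it. One has to impose \eqref{eq:parity}. We also assume $r\geq3$, because a reflexive sheaf of rank two has $c_3\geq0$.

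\section{Method and Main Result}\label{sec:method}

Let $X$ be a Calabi-Yau threefold and $\kappa$ a K\"ahler class. By the hard Lefschetz theorem the products of two K\"ahler classes form an open cone in $H^4(X,\bbR)$. Let $\cK$ be a closed cone whose non-zero elements are such products. For Picard number one we can take for $\cK$ the whole positive half-line. Our main result consists of the following two statements.

\begin{thm}\label{thm:existence}
Given $\kappa$, $\cK$ and $c_1\in H^2(X,\bbZ)$, there exists $\epsilon>0$ with the following property. Let $r\geq3$ and $c_3$ be integers and let $c_2\in H^4(X,\bbZ)$ be a class with image in $\cK$. If \eqref{eq:parity} holds and
$$
r+|c_3|\leq\epsilon\,|c_2|^2,
$$
then there is a $\kappa$-stable vector bundle on $X$ with rank $r$ and Chern classes $c_1,c_2,c_3$.
\end{thm}

\begin{thm}\label{thm:bound}
Given $\kappa$, there exists $C>0$ such that every $\kappa$-polystable bundle $E$ on $X$ with $c_1(E)=0$ and without trivial direct summand satisfies
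$$
\operatorname{rank}E+|c_3(E)|+h^1(E)+h^2(E)\leq C\,(c_2(E)\cdot\kappa)^2 .
$$
\end{thm}

On $\cK$ the quantities $|c_2|$ and $c_2\cdot\kappa$ are comparable. So each theorem shows that the exponent in the other is optimal. They have the following consequences.

\begin{cor}\label{cor:DRY}
Fix $\kappa$, $C_0$ and $c_1$, and consider the triples $(r,c_2,c_3)$ with $r\geq 3$ which satisfy \eqref{eq:parity} and \eqref{eq:DRY}.
\begin{enumerate}
\item If $X$ has Picard number one, all but finitely many of them belong to stable vector bundles.
\item Let $\mathcal C$ be a closed cone whose non-zero elements are K\"ahler classes. There is $R>0$, independent of $r$, such that every triple with $\tilde H\in\mathcal C$ and $|\tilde H|\geq R$ belongs to a $\kappa$-stable vector bundle.
\end{enumerate}
\end{cor}

Conditions \eqref{eq:DRY} are invariant under twisting by line bundles. Hence for a fixed rank the corollary covers all values of $c_1$, with the exceptions counted up to twisting.

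\begin{cor}\label{cor:finite}
The $\kappa$-polystable bundles of all ranks which have $c_1=0$, have no trivial summand and satisfy \eqref{eq:fivebrane} with $W$ effective or zero form a bounded family. If $X$ has Picard number one, the gauge bundle of every solution of \eqref{eq:strominger} on $X$ is the sum of a trivial bundle and a member of this family.
\end{cor}

By Theorem~\ref{thm:existence}, the normalized discriminant $(2rc_2-(r-1)c_1^2)\cdot\kappa/r^2$ of stable bundles of rank $r\geq3$ takes arbitrarily small values on every Calabi-Yau threefold. On surfaces the opposite is true.

\begin{thm}\label{thm:surface}
Let $S$ be a simply connected smooth projective surface and $\kappa$ a K\"ahler class. There exists $\epsilon>0$ such that every $\kappa$-stable torsion-free sheaf of rank $r$ on $S$ satisfies
$$
2rc_2-(r-1)c_1^2\geq\epsilon\,(r^2-1).
$$
\end{thm}

For K3 surfaces this is Mukai's inequality. A gap of this kind is closely related to a conjecture of Fu, Li and Zhao \cite{FLZ} on surfaces with $b_1=0$, to which Dell \cite{Dell} found counterexamples with infinite fundamental group.

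We now describe the method. The bundles in Theorem~\ref{thm:existence} come from elementary transformations, a tool due to Maruyama \cite{Mar78} which was applied to the quintic in \cite{DG}. We perform two transformations in opposite directions on an essentially trivial bundle, along two linearly equivalent surfaces. The surfaces are fixed once and for all, and carry line bundles $L_1$ and $L_2$ of large degree $d$. Then $c_2$ is linear in the $L_i$, while $c_3$ is a difference of two quadratic expressions. If the first surface contains suitable curves, the four squares theorem allows us to reach every admissible value exactly. A destabilizing subsheaf would produce a relation of bounded degree among $r$ sections of $L_1$ or of $L_2$. These line bundles have about $d^2$ sections, so general choices satisfy no such relation as long as $r\leq\epsilon d^2$.

For Theorem~\ref{thm:bound} we show that a bundle whose rank is large compared with its Yang-Mills energy has a holomorphic section. Since $X$ is simply connected, such a bundle has an almost parallel frame, with an error controlled by the energy alone. On a curve, this frame gives \emph{upper} bounds for the number of sections. This step is modelled on the semicontinuity of normalized kernel dimensions which underlies L\"uck's approximation theorem \cite{Lueck}. On a surface, the Riemann-Roch formula converts the upper bounds into a lower bound for $h^0$. Finally, Mumford's regularity argument \cite{Mum} bounds the obstruction to lifting sections from the surface to $X$.

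\section{Existence of stable bundles}\label{sec:existence}

Let $M$ be the line bundle with first Chern class $c_1$, and put $E_0=\cO_X^{\oplus r-1}\oplus M$ with $r\geq3$. Let $\Sigma$ be a very ample class and let $\Sigma_1,\Sigma_2\in|\Sigma|$ be smooth surfaces which meet transversally in a smooth connected curve $\Gamma$. We write $\iota$ for both inclusions into $X$, and $\sigma_1$ for an equation of $\Sigma_1$. For a line bundle $L$ on $\Sigma_i$ put
$$
Q(L)=L^2-L\cdot\Sigma .
$$
The canonical class of $\Sigma_i$ is the restriction of $\Sigma$, so $Q(L)$ is even.

Let $L_i$ be a line bundle on $\Sigma_i$. Given surjections $f\colon E_0\to\iota_*L_1$ and $g\colon (E')^*\to\iota_*L_2$, where $E'=\ker f$, we define $E$ by $E^*=\ker g$. Both $E'$ and $E$ are locally free, and we have exact sequences
\begin{equation}\label{eq:sequences}
0\to E'\to E_0\to\iota_*L_1\to0,\qquad 0\to E'\to E\to\iota_*(L_2^{-1}(\Sigma))\to0 .
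\end{equation}
Note that $E_0^*\subset(E')^*$, so that $g$ is defined on $E_0^*$. The bundles $E_0$, $E'$ and $E$ have the same generic fibre. Hence a saturated subsheaf $S\subset E$ determines saturated subsheaves $S'\subset E'$ and $S_0\subset E_0$. We denote their annihilators in the dual bundles by a superscript $\perp$.

\begin{lemma}\label{lemma:chern}
The Chern classes of $E$ are $c_1(E)=c_1$ and
\begin{equation}\label{eq:chern}
c_2(E)=\iota_*L_1+\iota_*L_2-\Sigma^2,\qquad c_3(E)=c_1\cdot c_2(E)+Q(L_2)-Q(L_1).
\end{equation}
For a saturated subsheaf $S\subset E$ we have
\begin{equation}\label{eq:sub}
c_1(S)=c_1(S_0)+(1-a-a')\Sigma .
\end{equation}
Here $a=1$ if $f$ is non-zero on $S_0$ and $a=0$ otherwise, and $a'=1$ if $g$ is non-zero on $S_0^\perp$ and $a'=0$ otherwise.
\end{lemma}

\begin{proof}
By Riemann-Roch without denominators \cite[\S15.3]{Ful}, we have in integral cohomology
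$$
c(\iota_*L_1)^{-1}=1-\Sigma+\iota_*L_1-L_1^2,\qquad c\big(\iota_*(L_2^{-1}(\Sigma))\big)=1+\Sigma+\iota_*L_2+L_2^2 .
$$
By \eqref{eq:sequences}, $c(E)$ is the product of these two classes with $1+c_1$. This gives \eqref{eq:chern}.

The sheaf $S'$ is the kernel of $f$ on $S_0$, so $c_1(S')=c_1(S_0)-a\Sigma$. Likewise $S^\perp$ is the kernel of $g$ on $(S')^\perp$, and $(S')^\perp$ agrees with $S_0^\perp$ at the generic point of $\Sigma_2$. So $c_1(S^\perp)=c_1((S')^\perp)-a'\Sigma$. Now \eqref{eq:sub} follows from $c_1(S)=c_1(S^\perp)+c_1(E)$, the same identity for $S'$, and $c_1(E)=c_1(E')+\Sigma$.
\end{proof}

The next lemma provides the maps $f$ and $g$.

\begin{lemma}\label{lemma:general}
Let $h$ be a positive integer and suppose that:
\begin{enumerate}
\item[(a)] each of the line bundle summands of $E_0^*\otimes L_1$ on $\Sigma_1$ and of $E_0\otimes L_2(-\Sigma)$ on $\Sigma_2$ is globally generated and has at least $h$ independent sections;
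\item[(b)] $H^1(\Sigma_2,E_0\otimes L_2(-\Sigma))=0$ and $h^0(\Gamma,E_0\otimes L_2)>h^0(\Gamma,L_1\otimes L_2)$.
\end{enumerate}
Then surjections $f$ and $g$ as above exist. Given finitely many line bundles $N$ on $X$, they can be chosen so that each of the maps
\begin{align*}
f&\colon H^0(\Sigma_1,E_0\otimes N)\to H^0(\Sigma_1,L_1\otimes N),\\
g&\colon H^0(\Sigma_2,E_0^*\otimes N)\to H^0(\Sigma_2,L_2\otimes N)
\end{align*}
whose domain has dimension at most $h$ is injective.
\end{lemma}

\begin{proof}
A general $f\in H^0(\Sigma_1,E_0^*\otimes L_1)$ vanishes nowhere, since the bundle is globally generated and $r>\dim\Sigma_1$. For a non-zero $\varphi\in H^0(\Sigma_1,E_0\otimes N)$ the linear map $f\mapsto f(\varphi)$ has rank at least $h$, because multiplication by a non-zero component of $\varphi$ is injective. Up to scale, $\varphi$ depends on fewer than $h$ parameters. So a general $f$ annihilates no such $\varphi$.

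Fix such an $f$. A map $g$ is a section of $E'\otimes L_2$ over $\Sigma_2$, and by transversality $E'|_{\Sigma_2}$ is the kernel of $E_0|_{\Sigma_2}\to L_1|_\Gamma$. By (b), there is a non-zero section of $E_0\otimes L_2$ over $\Gamma$ which is annihilated by $f$, and it extends to $\Sigma_2$. This gives $g_0\in H^0(\Sigma_2,E'\otimes L_2)$ with only finitely many zeros on $\Gamma$. Multiplication by $\sigma_1$ maps $E_0(-\Sigma)$ into $E'$, and we take
$$
g=g_0+\sigma_1g',\qquad g'\in H^0(\Sigma_2,E_0\otimes L_2(-\Sigma))\ \text{ general}.
$$
Away from $\Gamma$ the map $\sigma_1\colon E_0(-\Sigma)\to E'$ is an isomorphism, so $g$ has no zeros there, again because $r>2$. On $\Gamma$ the image of $g$ in $E_0\otimes L_2$ equals that of $g_0$, and so vanishes on a finite set independent of $g'$. At a point of this set the map $\sigma_1$ has rank one on the fibres, and $g'$ takes arbitrary values. Hence the general $g$ does not vanish there either.

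Finally, for a non-zero $\varphi\in H^0(\Sigma_2,E_0^*\otimes N)$ the map $g'\mapsto g(\varphi)$ is affine, and its linear part has rank at least $h$. We conclude as for $f$.
\end{proof}

Subsheaves of $E_0$ of bounded degree have sections after a twist which does not depend on the rank. This is what makes the construction uniform in $r$.

\begin{lemma}\label{lemma:cramer}
Given $D_0>0$ there is a line bundle $N$, independent of $r$, with the following property. If $S_0$ is a non-zero saturated subsheaf of $E_0$ or of $E_0^*$ with $\deg S_0\geq-D_0$, then for $i=1,2$ the sheaf $S_0\otimes N$ has a section which does not vanish identically on $\Sigma_i$. Moreover, every non-zero subsheaf of $E_0$ has degree at most $|\deg M|$.
\end{lemma}

\begin{proof}
Let $s$ be the rank of $S_0$. Choose $s$ summands $M_1,\dots,M_s$ such that the projection $S_0\to\bigoplus M_j$ is generically an isomorphism. Its determinant vanishes on an effective divisor $D$, and $\det S_0=(\bigotimes M_j)(-D)$. At most one $M_j$ is non-trivial. This proves the last assertion and gives $\deg D\leq D_0+|\deg M|$. So there are only finitely many possibilities for the line bundle $M_1(-D)$.

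The adjugate of the projection is a non-zero map $M_1(-D)\to S_0$. It is defined where $S_0$ is locally free, and extends because $S_0$ is reflexive. Choose $N$ such that $N\otimes M_1(-D)$ has a section in each of the finitely many cases. Then $S_0\otimes N$ has a non-zero section. If it vanishes to order $k$ along $\Sigma_i$, we divide by the $k$-th power of the equation of $\Sigma_i$, which is possible since $S_0$ is saturated. We then multiply by a section of $k\Sigma$ which is not identically zero on $\Sigma_i$.
\end{proof}

To reach all Chern classes we need a surface with enough line bundles.

\begin{lemma}\label{lemma:surface}
Let $A$ be very ample. For $m\gg0$ there are a smooth surface $\Sigma_1\in|mA|$, a subgroup $\Lambda\subset\Pic\Sigma_1$ containing the restriction of $\Pic X$, and a number $t_0>0$ such that:
\begin{enumerate}
\item $\iota_*\Lambda=H^4(X,\bbZ)$;
\item for every integer $t\geq t_0$ there is $v\in\Pic\Sigma_1$ with $\iota_*v=0$, $v\cdot\Lambda=0$, $v^2=-2t$ and $|v|=O(\sqrt t\,)$.
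\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Voisin \cite{Voi}, $H^4(X,\bbZ)$ is generated by the classes of curves. We may take the generators to be smooth and disjoint, by the following argument of Kleiman \cite{Kle}. The class of a curve is $-c_2$ of its structure sheaf. Resolving this sheaf and twisting, we see that $H^4(X,\bbZ)$ is generated by the second Chern classes of finitely many globally generated bundles, including sums of two very ample line bundles. The corresponding degeneracy loci of general sections are smooth, pairwise disjoint curves $Z_j$.

Next choose smooth curves $G_1,G_1',\dots,G_6,G_6'$, each the intersection of two members of $|A|$. By Bertini's theorem we can arrange that $G_5$ and $G_6$ meet in one point, with distinct tangents, and that there are no other intersections among these curves and the $Z_j$. The union of all the curves is smooth except for one node. So for $m\gg0$ it lies on a smooth surface $\Sigma_1\in|mA|$, by \cite{AK}. Let $\Lambda$ be generated by $\Pic X$ and the $Z_j$. Then (1) holds.

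By adjunction, $G_i^2=(G_i')^2=-n$ on $\Sigma_1$, where $n=(m-2)A^3>0$. The classes $v_i=G_i-G_i'$ satisfy $\iota_*v_i=0$, $v_i\cdot\Lambda=0$ and $v_i^2=-2n$. They are mutually orthogonal except that $v_5\cdot v_6=1$. For $v=x_1v_1+\dots+x_4v_4+v_5+yv_6$ we get
$$
-\tfrac12v^2=n(x_1^2+\dots+x_4^2+1+y^2)-y .
$$
Given $t\geq t_0:=n(1+n^2)$, choose $0\leq y<n$ with $y\equiv-t\pmod n$. The integer $(t+y)/n-1-y^2$ is non-negative and hence a sum of four squares. This proves (2).
\end{proof}

We can now prove the existence theorem.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $A_*B_*$ be a product of two K\"ahler classes and let $A$ be a rational class close to $A_*$. By the hard Lefschetz theorem, all classes close to $A_*B_*$ have the form $AB$ with $B$ close to $B_*$. By compactness we may therefore assume that $\cK=A\cdot\cK'$, where $A$ is very ample and $\cK'$ is a closed cone whose non-zero elements are K\"ahler.

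Put $\mu_0=|\deg M|$. Fix $\Sigma=mA$ and $\Sigma_1$ as in Lemma~\ref{lemma:surface}, with $m$ so large that $\deg\Sigma>2\mu_0$. Fix a general $\Sigma_2\in|\Sigma|$. Let $N$ be given by Lemma~\ref{lemma:cramer} for $D_0=2\mu_0+\deg\Sigma$. All constants below depend only on these choices. Write $d=|c_2|$. Since $3\leq r\leq\epsilon d^2$, the number $d$ is large when $\epsilon$ is small.

We first choose the line bundles. The subgroup $\Sigma\cdot\Pic X$ has finite index in $H^4(X,\bbZ)$. So we can write
$$
c_2+\Sigma^2=\Sigma\cdot B+\iota_*Z,
$$
with $B\in\Pic X$ and with $Z$ in a fixed finite subset of $\Lambda$. For large $d$, the class $B/d$ lies in a fixed compact subset of the K\"ahler cone. Write $B=B_1+B_2$ with integral classes $B_i=B/2+O(1)$. For $k\in\bbZ$ put
$$
q(k)=Q\big((B_2+kA)|_{\Sigma_2}\big)-Q\big((B_1-kA)|_{\Sigma_1}+Z\big).
$$
The terms in $k^2$ cancel. Thus $q(k)=q(0)+kw$, where $q(0)=O(d)$ and $w=2\Sigma\cdot A\cdot B+O(1)$ is positive and comparable to $d$. The integer $T=c_3-c_1c_2$ is even, and $T=O(\epsilon d^2+d)$. Let $k$ be the largest integer with $q(k)\leq T-2t_0$. Then $k=O(\epsilon d+1)$, and $T-q(k)=2t$ for an integer $t$ with $t_0\leq t=O(d)$. Take $v$ from Lemma~\ref{lemma:surface} for this $t$, and set
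$$
L_1=(B_1-kA)|_{\Sigma_1}+Z+v,\qquad L_2=(B_2+kA)|_{\Sigma_2}.
$$
Then $\iota_*L_1+\iota_*L_2-\Sigma^2=c_2$ and $Q(L_2)-Q(L_1)=q(k)-v^2=T$. By Lemma~\ref{lemma:chern}, a bundle $E$ built from $L_1$ and $L_2$ has the required Chern classes.

Next we choose the maps. We have $L_i=\frac12B|_{\Sigma_i}+O(\epsilon d+\sqrt d\,)$. For small $\epsilon$, the class $L_i/d$ therefore lies in a fixed compact subset of the ample cone of $\Sigma_i$. By Fujita's vanishing theorem and Castelnuovo-Mumford regularity \cite[\S\S1.4, 1.8]{Laz}, the twist of $L_i$ by any fixed line bundle is then globally generated and has no higher cohomology. By Riemann-Roch it has at least $\delta d^2$ sections, for a fixed $\delta>0$. The degrees of $L_1$ and $L_2$ on $\Gamma$ are comparable to $d$ and their ratio is close to one. Since $r\geq3$, this gives $h^0(\Gamma,E_0\otimes L_2)>h^0(\Gamma,L_1\otimes L_2)$. So Lemma~\ref{lemma:general} applies with $h=\lfloor\delta d^2\rfloor$. The spaces $H^0(\Sigma_1,E_0\otimes N)$ and $H^0(\Sigma_2,E_0^*\otimes N)$ have dimension $O(r)=O(\epsilon d^2)$. For small $\epsilon$ we can thus choose $f$ and $g$ to be injective on them.

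It remains to prove that $E$ is stable. Let $S\subset E$ be saturated, of rank $0<s<r$. It is enough to show that $\deg S<-\mu_0$, since $\frac sr\deg E\geq-\mu_0$. If $\deg S_0<-\mu_0-\deg\Sigma$, this follows from \eqref{eq:sub}. Otherwise $S_0$ and $S_0^\perp$ both have degree at least $-D_0$, because $\deg S_0^\perp=\deg S_0-\deg M$. By Lemma~\ref{lemma:cramer} and the injectivity of $f$ and $g$, we then have $a=a'=1$. Hence
$$
\deg S=\deg S_0-\deg\Sigma\leq\mu_0-\deg\Sigma<-\mu_0 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DRY}]
Since $c_1$ is fixed, \eqref{eq:DRY} gives
$$
c_2=r\big(\tilde H^2+c_2(X)/24\big)+O(1),\qquad |c_3|=O\big(r\tilde H^3+|c_2|+1\big).
$$
In case (1), $c_2(X)$ is a positive multiple of the square of an ample class, by Yau's theorem. So $r+r|\tilde H|^2=O(|c_2|+1)$, and only finitely many triples have $|c_2|$ below a given bound. When $|c_2|$ is large, $c_2$ lies on the positive half-line and $r+|c_3|=O(|c_2|^{3/2})$. Then Theorem~\ref{thm:existence} applies.

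In case (2), for large $R$ the class $c_2$ lies in a fixed cone $\cK$, and $|c_2|$ is comparable to $r|\tilde H|^2$. Hence $r+|c_3|=O(r|\tilde H|^3)=O(|c_2|^2/R)$, and Theorem~\ref{thm:existence} applies again.
\end{proof}

\section{Bounds on the rank and the spectrum}\label{sec:bounds}

In this section $C$ denotes constants which depend on the base manifold and its auxiliary data, but never on the bundle or its rank. The first lemma is the place where simple connectivity is essential.

\begin{lemma}\label{lemma:frame}
Let $Y$ be a compact simply connected Riemannian manifold. Let $E$ be a Hermitian bundle of rank $r$ on $Y$ with a unitary connection, and put $e=\|F\|^2_{L^2}$. There is a smooth bundle map $\Phi\colon Y\times\bbC^r\to E$, of operator norm at most one at each point, such that
$$
\int_Y|\nabla\Phi|^2+\tr(1-\Phi\Phi^*)\leq Ce .
$$
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many open geodesic balls $B_\alpha$ of the same small radius. Let $U_\alpha$ be the concentric ball of three times this radius, identified with a Euclidean ball by normal coordinates. For $y\in U_\alpha$, parallel transport along the straight rays from $y$ gives a unitary frame $\Phi^y$ over $U_\alpha$. The usual formula for the radial gauge yields
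$$
|\nabla\Phi^y|(x)\leq C\int_0^1|F|\big(y+t(x-y)\big)\,dt .
$$
We square this inequality and integrate over $x$ and $y$. Changing the variable $x$ when $t\geq\frac12$ and the variable $y$ when $t\leq\frac12$, we see that the result is at most $Ce$. A suitable choice of $y$ therefore gives a unitary frame $\Phi_\alpha$ with $\int_{U_\alpha}|\nabla\Phi_\alpha|^2\leq Ce$.

If $B_\alpha$ meets $B_\beta$, the function $u=\Phi_\alpha^*\Phi_\beta$ is defined on $B_\beta$, takes values in $U(r)$, and satisfies $\int|du|^2\leq Ce$. By the Poincar\'e inequality, $\iint|u(x)-u(y)|^2\,dx\,dy\leq Ce$. Evaluating $u$ at a suitable point, we obtain constant matrices $u_{\alpha\beta}=u_{\beta\alpha}^{-1}\in U(r)$ with
$$
\int_{B_\alpha\cap B_\beta}|\Phi_\alpha u_{\alpha\beta}-\Phi_\beta|^2\leq Ce .
$$
It follows that $|u_{\alpha\beta}u_{\beta\gamma}u_{\gamma\alpha}-1|^2\leq Ce$ for every triangle in the nerve of the cover.

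Multiplying the frames by constant unitary matrices, we may assume that $u_{\alpha\beta}=1$ on a spanning tree of the nerve. The $B_\alpha$ are connected, so the fundamental group of the nerve is a quotient of $\pi_1(Y)$ and is trivial. Hence the loop determined by any remaining edge is a fixed product of conjugates of boundaries of triangles. The Hilbert-Schmidt distance on $U(r)$ is bi-invariant, so $|u_{\alpha\beta}-1|^2\leq Ce$ for all edges. Therefore $\int_{B_\alpha\cap B_\beta}|\Phi_\alpha-\Phi_\beta|^2\leq Ce$.

Let $\rho_\alpha$ be a partition of unity subordinate to the cover and put $\Phi=\sum\rho_\alpha\Phi_\alpha$. Its operator norm is at most one. The estimate follows from the identities
\begin{align*}
\nabla\Phi&=\sum_\alpha\rho_\alpha\nabla\Phi_\alpha+\sum_{\alpha,\beta}\rho_\beta\,d\rho_\alpha\,(\Phi_\alpha-\Phi_\beta),\\
\tr(1-\Phi\Phi^*)&=\frac12\sum_{\alpha,\beta}\rho_\alpha\rho_\beta\,|\Phi_\alpha-\Phi_\beta|^2 .\qedhere
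\end{align*}
\end{proof}

Now let $\Gamma$ be a compact Riemann surface with a K\"ahler metric. Let $V$ be a Hermitian holomorphic bundle of rank $r$ on $\Gamma$, and let $\Phi\colon\Gamma\times\bbC^r\to V$ be a smooth map of operator norm at most one. Put
$$
e_\Gamma=\int_\Gamma|F|^2+|\nabla\Phi|^2+\tr(1-\Phi\Phi^*) .
$$
The dual bundle $V^*$, with the complex conjugate of $\Phi$, has the same value of $e_\Gamma$.

\begin{lemma}\label{lemma:curve}
For a Hermitian holomorphic line bundle $L$ on $\Gamma$ we have
$$
h^0(V\otimes L)\leq r\,h^0(L)+Ce_\Gamma .
$$
The constant is uniform in compact smooth families of pairs $(\Gamma,L)$ in which $h^0(L)$ is constant.
\end{lemma}

\begin{proof}
We first find a large space of sections satisfying a uniform pointwise bound, by an argument of Birman-Schwinger type. Let $\phi=i\Lambda F_V$ and $b=1+i\Lambda F_L$. Let $G=(\nabla^*\nabla+1)^{-1}$, acting on sections of $V\otimes L$. By the Bochner formula, a holomorphic section satisfies
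\begin{equation}\label{eq:bochner}
s=G(bs+\phi s).
\end{equation}
By Kato's inequality \cite{HSU}, the operator norm of the kernel $G(x,y)$ is at most the kernel $G_0(x,y)$ of $(d^*d+1)^{-1}$ on functions. The latter has a logarithmic singularity, so $\sup_x\int G_0(x,y)^2dy\leq C$. Consequently $\|Gu\|_{L^\infty}\leq C\|u\|_{L^2}$, and the operator $T=\phi G$ on $L^2$ satisfies
$$
\|T\|_{HS}^2\leq\iint|\phi(x)|^2G_0(x,y)^2\,dx\,dy\leq Ce_\Gamma .
$$
Let $P$ be the spectral projection of $TT^*$ for the eigenvalues larger than $\frac14$. Then $P$ has rank at most $4\|T\|^2_{HS}$, and $(1-P)T$ has operator norm at most $\frac12$. The subspace
$$
\mathcal U=\{s\in H^0(V\otimes L):P(\phi s)=0\}
$$
thus has codimension at most $Ce_\Gamma$. For $s\in\mathcal U$, equation \eqref{eq:bochner} gives $\phi s=(1-P)T(bs+\phi s)$, whence $\|\phi s\|_{L^2}\leq\|bs\|_{L^2}$. Using \eqref{eq:bochner} once more, we get $\|s\|_{L^\infty}\leq C\|s\|_{L^2}$.

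Let $s_i$ be an orthonormal basis of $\mathcal U$. The last estimate says that $\sum_is_i(x)s_i(x)^*\leq C\cdot\mathrm{Id}$ at every point. Consider the sections $t_i=\Phi^*s_i$ of $L^{\oplus r}$. Since $\dbar t_i=(\nabla^{0,1}\Phi^*)s_i$, we obtain
$$
\sum_i\|\dbar t_i\|^2\leq C\int_\Gamma|\nabla\Phi|^2,\qquad
\sum_i\big(1-\|t_i\|^2\big)\leq C\int_\Gamma\tr(1-\Phi\Phi^*) .
$$
Let $\Pi$ be the orthogonal projection onto $H^0(L)^{\oplus r}$. Then $\|t_i\|^2\leq\|\Pi t_i\|^2+C\|\dbar t_i\|^2$, where $C$ is the inverse of the first positive eigenvalue of $\dbar^*\dbar$ on $L$. This eigenvalue varies continuously in families with constant $h^0(L)$. Finally, $\Phi^*$ has operator norm at most one, so $\sum_i\|\Pi\Phi^*s_i\|^2\leq\operatorname{rank}\Pi=r\,h^0(L)$. Altogether, $\dim\mathcal U\leq r\,h^0(L)+Ce_\Gamma$.
\end{proof}

For twists of negative degree we need a summable estimate.

\begin{lemma}\label{lemma:negative}
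Let $L_0,L_1,\dots$ be line bundles on $\Gamma$ with $\deg L_j\leq-j-1$. Then $\sum_jh^0(V\otimes L_j)\leq Ce_\Gamma$, and the terms with $j>C\sqrt{e_\Gamma}$ vanish.
\end{lemma}

\begin{proof}
Let $V_i$ be the Harder-Narasimhan factors of $V$, with ranks $r_i$ and slopes $\mu_i$. The inequality of Atiyah and Bott \cite{AB} states that
$$
\sum_ir_i\mu_i^2\leq\frac{\operatorname{Vol}(\Gamma)}{4\pi^2}\int_\Gamma|F|^2\leq Ce_\Gamma .
$$
A semistable bundle of rank $r_i$ and slope $\mu$ has no sections if $\mu<0$, and at most $r_i(\mu+1)$ otherwise. So $h^0(V_i\otimes L_j)$ is zero unless $j+1\leq\mu_i$, in which case it is at most $r_i\mu_i$. Both assertions follow.
\end{proof}

We pass from curves to surfaces. Let $Y$ be either a Calabi-Yau threefold or a simply connected smooth projective surface, with a fixed K\"ahler form. Fix a very ample line bundle $\cO(1)$ with $H^1(Y,\cO(j))=0$ for all $j\geq0$.

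\begin{prop}\label{prop:surface}
Let $E$ be a Hermitian holomorphic bundle of rank $r$ on $Y$ with $c_1(E)=0$, and put $e=\|F\|^2_{L^2}$. Let $S=Y$ if $Y$ is a surface. If $Y$ is a threefold, let $S$ be a suitable smooth member of $|\cO(1)|$. Then $V=E|_S$ satisfies
$$
h^0(S,V)\geq r-Ce,\qquad\sum_{j\geq0}h^1(S,V(-j))\leq C(e+e^2).
$$
\end{prop}

\begin{proof}
Consider the pairs $\Gamma\subset S$ cut out on $Y$ by $\dim Y-1$ members of $|\cO(1)|$, where $\Gamma$ is a curve. The canonical bundle $K_S$ is the restriction of a fixed line bundle on $Y$. We have $H^1(S,\cO(j))=0$ for $j\geq0$; in the threefold case this holds because all twists of $\cO_Y$ have vanishing $H^1$ and $H^2$. Fix a small closed ball $\mathcal T$ in the parameter space over which $S$ and $\Gamma$ are smooth and the numbers $h^0(\Gamma,K_S(-j))$, $j\geq 0$, are constant. The linear system has no base points, so the universal curve maps submersively to $Y$. Hence
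$$
\int_{\mathcal T}\int_{\Gamma}\psi\leq C\int_Y\psi
$$
for every function $\psi\geq0$ on $Y$. Taking $\Phi$ from Lemma~\ref{lemma:frame}, we find a pair in $\mathcal T$ with $e_\Gamma\leq Ce$. Moreover $|c_2(V)|\leq Ce$, by the Chern-Weil formula on $Y$.

Let $L$ be one of $\cO(-1)$, $\cO$ and $K_S$, and let $V'$ be $V$ or $V^*$. The restriction sequences for $\Gamma\subset S$ give
\begin{equation}\label{eq:upper}
h^0(S,V'\otimes L)\leq\sum_{j\geq0}h^0(\Gamma,V'\otimes L(-j))\leq r\sum_{j\geq0}h^0(\Gamma,L(-j))+Ce .
\end{equation}
Here we used Lemma~\ref{lemma:curve} for the finitely many terms with $\deg L(-j)\geq0$, and Lemma~\ref{lemma:negative} for the rest. The last sum equals $0$ for $L=\cO(-1)$ and $1$ for $L=\cO$. For $L=K_S$ it equals $p_g=h^0(S,K_S)$, because $H^1(S,K_S(-j))=0$ for $j\geq1$. By Serre duality we conclude that
$$
h^0(V(-1))\leq Ce,\qquad h^0(V)\leq r+Ce,\qquad h^2(V)\leq rp_g+Ce .
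$$
On the other hand $\chi(V)=r(1+p_g)-c_2(V)$. Therefore $h^0(V)-h^1(V)\geq r-Ce$. This proves the first assertion, and also that $h^1(V)\leq Ce$.

Put $m_j=h^1(S,V(-j))$. The restriction sequences give
\begin{align*}
m_1&\leq m_0+h^0(\Gamma,V)-h^0(S,V)+h^0(S,V(-1)),\\
m_{j+1}&\leq m_j+h^0(\Gamma,V(-j))\qquad(j\geq1).
\end{align*}
Since $h^0(\Gamma,V)\leq r+Ce$, the first line shows that $m_1\leq Ce$. The second line and Lemma~\ref{lemma:negative} then show that $m_j\leq Ce$ for all $j$.

To see that $m_j$ vanishes for large $j$, we follow \cite[Lecture~14]{Mum}. Let $V^\vee=V^*\otimes K_S$, so that $m_j=h^1(S,V^\vee(j))$. The space $H^1(\Gamma,V^\vee(j))$ is dual to $H^0(\Gamma,V(1-j))$. By Lemma~\ref{lemma:negative} it vanishes for all $j\geq j_0$, with $j_0\leq C(1+\sqrt e)$. For $j>j_0$ we therefore have $m_j\leq m_{j-1}$, with equality exactly when the restriction
$$
H^0(S,V^\vee(j))\to H^0(\Gamma,V^\vee(j))
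$$
is onto. The sheaf $V^\vee|_\Gamma$ is $(j_0+1)$-regular. So if the restriction is onto for one $j>j_0$, it is onto for all larger $j$. In that case $m_j$ is constant from then on, and hence zero by Serre vanishing. Thus from $j_0$ on the sequence $m_j$ decreases strictly until it reaches zero. It follows that $m_j=0$ for $j>C(1+e)$, which proves the second assertion.
\end{proof}

We are now ready to prove the remaining results of Section~\ref{sec:method}.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Give $E$ a Hermitian-Yang-Mills metric with respect to a fixed K\"ahler form in $\kappa$. By \eqref{eq:energy}, $e$ is a fixed multiple of $c_2(E)\cdot\kappa$. Let $S$ and $V$ be as in Proposition~\ref{prop:surface}. We have $H^1(X,E(-j))=0$ for $j\gg0$, and exact sequences
$$
H^1(X,E(-j-1))\to H^1(X,E(-j))\to H^1(S,V(-j)).
$$
Hence $h^1(E(-1))$ and $h^1(E)$ are at most $C(e+e^2)$. The same applies to $h^2(E)=h^1(E^*)$. Since $E$ is polystable of degree zero and has no trivial summand, $h^0(E)=h^3(E)=0$. Therefore
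$$
r-Ce\leq h^0(S,V)\leq h^1(X,E(-1))\leq C(e+e^2).
$$
As $r\geq1$, this bounds $e$ from below by a positive constant, so that $e+e^2\leq Ce^2$. Finally $c_3(E)=2\chi(E)=2(h^2(E)-h^1(E))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Taking the double dual preserves stability and does not increase the left-hand side. So we may assume that the sheaf is a bundle $E$, with a Hermite-Einstein metric. The bundle $\operatorname{End}E$ has rank $r^2$, $c_1=0$ and $h^0=1$. Its energy is a fixed multiple of $c_2(\operatorname{End}E)=2rc_2-(r-1)c_1^2$. Proposition~\ref{prop:surface} gives $1\geq r^2-C\,c_2(\operatorname{End}E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
By \eqref{eq:energy} and \eqref{eq:fivebrane}, the numbers $c_2(E)\cdot\kappa$ and $[W]\cdot\kappa$ lie between $0$ and $c_2(X)\cdot\kappa$. So there are finitely many possibilities for $[W]$ and $c_2(E)$. By Theorem~\ref{thm:bound} there are finitely many possibilities for the rank and for $c_3(E)$. Semistable sheaves with given rank and Chern classes form a bounded family, by \cite{Mar81} for rational $\kappa$ and \cite[Proposition~6.3]{GT} in general. If the Picard number is one, the class $[\|\Omega\|_\omega\omega^2]$ of any solution is a positive multiple of $\kappa^2$, so its gauge bundle is $\kappa$-polystable.
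\end{proof}

\section{Examples}\label{sec:examples}

The construction of Section~\ref{sec:existence} also works for small classes, and reaches $c_2(E)=c_2(X)$. Let $X$ be a smooth quintic with hyperplane class $H$, so that $H^3=5$ and $c_2(X)=10H^2$.

\begin{prop}\label{prop:quintic}
There are stable bundles on $X$ with $c_1=0$ and $c_2=c_2(X)$, and hence solutions of the Strominger system, with the following invariants:
\begin{enumerate}
\item $c_3=50$ and any rank $3\leq r\leq55$;
\item $c_3=6$ and any rank $3\leq r\leq33$, provided that some smooth hyperplane section of $X$ contains two disjoint lines.
\end{enumerate}
\end{prop}

The hypothesis in (2) holds, for instance, for the Fermat quintic. For $r=3,4,5$ we obtain solutions without five-branes which have three net generations and unbroken gauge group $E_6$, $SO(10)$ and $SU(5)$ in the visible sector.

\begin{proof}
Take $M=\cO_X$, $\Sigma=H$ and $L_1=5H$, so that $h^0(L_1)=55$ and $Q(L_1)=100$. In case (1) take $L_2=6H$. Then $Q(L_2)=150$, and $L_2-H$ is globally generated with $h^0=55$ and $h^1=0$.

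In case (2) let $\Sigma_2$ contain the disjoint lines $\ell$ and $\ell'$. The classes $H-\ell$ and $H-\ell'$ are pencils without base points, with intersection number $3$. Put
$$
P=2(H-\ell)+3(H-\ell'),\qquad L_2=2H+P .
$$
Then $H\cdot P=20$ and $P^2=36$, so $L_2\cdot H=30$ and $Q(L_2)=106$. The line bundle $L_2-H=K_{\Sigma_2}+P$ is globally generated. By the Kawamata-Viehweg vanishing theorem it has $h^1=0$ and $h^0=5+\frac12(20+36)=33$.

In both cases $\Gamma$ is a plane quintic, with $h^0(\Gamma,L_2)=25$ and $h^0(\Gamma,L_1\otimes L_2)=50$. So Lemma~\ref{lemma:general} applies, with $h=55$ and $h=33$ respectively. We may assume that $f$ and $g$ are injective on constant vectors. If $r\leq5$ we may also assume that $f$ is injective on $H^0(\Sigma_1,\cO(1))^{\oplus r}$, which has dimension $4r$. By \eqref{eq:chern}, $c_2(E)\cdot H=25+30-5=50$, and $c_3(E)$ is as stated.

For stability we use \eqref{eq:sub}. If $c_1(S_0)\leq-2H$, then $\deg S<0$. If $c_1(S_0)=0$, then $S_0$ is a constant subbundle, so $a=a'=1$ and $\deg S<0$. If $c_1(S_0)=-H$, we need $a=1$ or $a'=1$. For $r\leq5$, the proof of Lemma~\ref{lemma:cramer} gives a section of $S_0(1)$ which is non-zero on $\Sigma_1$, so $a=1$.

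Suppose $r\geq6$. The Pl\"ucker coordinates of $S_0$ are linear forms. The Pl\"ucker quadrics vanish on $X$, and hence on $\mathbb P^4$. So the fibres of $S_0$ lie in a linear subspace of the Grassmannian of dimension at most four. All members of such a family contain a fixed subspace $U_1$ and lie in a fixed subspace $U_2$, with $\dim U_2/U_1\leq5$. Since $r\geq6$, either $S_0$ or $S_0^\perp$ contains a non-zero constant vector. Hence $a=1$ or $a'=1$.
\end{proof}

Note that for $c_1=0$ and $c_2=c_2(X)$, condition \eqref{eq:DRY} forces $r<24$. So the bundles of higher rank in Proposition~\ref{prop:quintic} already lie outside the conjectured region.

\section{Further Directions}\label{sec:further}

Several cases of the conjecture of \cite{DRY} are not covered by Corollary~\ref{cor:DRY}. These are the finitely many small classes for Picard number one, the classes for which $\tilde H$ is small or close to the boundary of the K\"ahler cone, and sequences in which $c_1$ grows with the rank. For the last of these it is natural to try elementary transformations whose corank is proportional to $r$.

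For the Strominger system the small classes matter most, since $c_2(X)$ need not lie in the range of Theorem~\ref{thm:existence}. Proposition~\ref{prop:quintic} shows that the construction can succeed well below that range. We do not know whether it does so on every Calabi-Yau threefold.

Finally, we have not estimated the constants. The one in Theorem~\ref{thm:bound} depends on the number of triangles needed to fill the loops in the proof of Lemma~\ref{lemma:frame}. An algebraic proof of the bound on the rank might give an explicit value, and with it the largest rank of a stable bundle with $c_1=0$ and $c_2=c_2(X)$ on a given threefold.

\end{document}
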